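\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Rational points on smooth varieties of large dimension]{Counting rational points on smooth varieties of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14G05 (11D45, 11P55, 14J45, 14M10)}

\begin{abstract}
The Batyrev--Manin conjecture predicts the rate of growth of the number of rational points of height at most $B$ on a projective variety. Fix $k$. We show that on every smooth projective variety of large dimension $n$ the predicted upper bound holds to within $1/k$ in the exponent, up to an error $O(B^{n-k})$. There is no restriction on the degree or the codimension. When the predicted exponent exceeds $n-k$ we obtain an asymptotic formula, except for one explicit class of fibrations. The proof shows that a smooth variety on which the determinant method fails to save $B^k$ is fibred in complete intersections of bounded degree.
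\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a smooth, geometrically irreducible projective variety of dimension $n$ over $\Q$. For an open subset $U\subset X$ we put
\[N(U,B)=\#\{x\in U(\Q):H(x)\le B\},\]
where $H$ is the usual height. This paper concerns what can be said about $N(U,B)$ when nothing is known about the equations of $X$.

The first answer is given by two questions of Serre \cite[Chapter 13]{Ser}. They ask whether the exponent $n$ is admissible for every non-linear variety of dimension $n$, and for every cover of $\PP^n$ of degree at least two. The former is now the dimension growth theorem, completed by Salberger \cite{Sal}. The latter has been settled for covers of degree at least four by Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV}. We refer to \cite{BPW} for a survey.

The exponent $n$ is rarely the true one. Heath-Brown and Pierce \cite{HBP} improved on it for smooth cyclic covers of large dimension, and observed that for the cover $y^r=F(x_0,\dots,x_n)$ with $\deg F=rw$ one should expect the exponent $n+1-w(r-1)$. This is an instance of a general prediction. Let $L$ be the hyperplane class, and set
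\[a=a(X)=\inf\{t\in\R: K_X+tL\text{ is pseudo-effective}\}.\]
Batyrev and Manin \cite{BM} conjecture that for each $\ep>0$ there is a dense open set $U$ with
\begin{equation}\label{BMconj}
N(U,B)\ll B^{a+\ep}.
\end{equation}

Outside special families, such as varieties with a large group action, the results in this direction are of two kinds. Those of the first kind improve on the exponent $n$ when the equations have a prescribed shape. They include the work of Heath-Brown \cite{HB94}, Marmon \cite{Mar08,Mar10b} and Verzobio \cite{Ver} on hypersurfaces and complete intersections, as well as \cite{HBP}. Those of the second kind give an asymptotic formula when the degree is very small compared with the dimension. They go back to Birch \cite{Bir}; see Diao and Wurzinger \cite{DW} for recent work on covers. The most general is the following theorem of Browning and Heath-Brown \cite[Theorem 1.1]{BHB17}. If
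\begin{equation}\label{BHB}
\dim X\ge(\deg X-1)2^{\deg X}-1,
\end{equation}
then $X$ satisfies the Hasse principle and weak approximation, and
\[N(X,B)=(c(X)+o(1))B^a.\]
Here $c(X)$ is Peyre's constant, which is positive if $X(\Q)\ne\emptyset$.

We shall make no assumption on the equations or on the degree.

\begin{thm}\label{main}
For every integer $k\ge1$ there is a number $n_0(k)$ with the following property. If $X\subset\PP^N$ is a smooth, geometrically irreducible projective variety over $\Q$ of dimension $n\ge n_0(k)$, then there is a dense open set $U\subset X$ such that
\[N(U,B)\ll_{X,k} B^{a+1/k}+B^{n-k}.\]
\end{thm}

The point is that $n_0(k)$ depends on $k$ alone. Thus in large dimension the invariant $a$ accounts for the first $k$ possible orders of growth. When $a$ is in this range we can say more.

\begin{thm}\label{asymp}
In Theorem \ref{main}, suppose that $a>n-k$. Then $U$ may be chosen to carry a smooth projective morphism $\pi:U\to S$ over $\Q$ whose fibres $X_t$ are complete intersections in their linear spans, of a fixed multidegree $(d_1,\dots,d_R)$ with $R\ge0$ and $d_i\ge2$. One has
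\begin{equation}\label{aformula}
a=n+1-\dim S-\sum_{i=1}^R(d_i-1),
\end{equation}
and $N(U,B)\gg B^a$ for large $B$ if $U(\Q)\neq\emptyset$. If $S$ is a point, or if the $d_i$ are all equal, then
\begin{equation}\label{manin}
N(U,B)=(c+o(1))B^a,\qquad c=\sum_{t\in S(\Q)}c(X_t)<\infty .
\end{equation}
\end{thm}

The formula (\ref{manin}) has the shape predicted by Batyrev and Tschinkel \cite{BT}. The varieties in Theorem \ref{asymp} have unbounded degree, and $S$ may be of general type. In the case excluded from (\ref{manin}), the formula (\ref{aformula}) gives $a\le n-3$. We therefore obtain the first part of the following result.

\begin{thm}\label{cor}
Let $k\ge3$, and let $X$ and $U$ be as in Theorems \ref{main} and \ref{asymp}.
\begin{enumerate}
\item[(i)] If $a\ge n-2$ then (\ref{manin}) holds. Otherwise $N(U,B)\ll B^{n-3+1/k}$.
\item[(ii)] If $-K_X=rL$ with $r>n-k$, then $X$ satisfies the Hasse principle and weak approximation, and $N(X,B)=(c(X)+o(1))B^r$.
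\end{enumerate}
\end{thm}

The proof runs as follows. We cut $X$ into linear sections of dimension $k+2$. Unless these are covered by curves of bounded degree, the determinant method gives $N(U,B)\ll B^{n-k}$, and a theorem of Angehrn and Siu gives $a<n-k$. If they are so covered, we show that the curves assemble into a smooth fibration of $X$ whose fibres have bounded degree. We then sum over the fibres. This needs an upper bound for each fibre which is essentially independent of its coefficients, and a proof that few fibres contain many small points.

Several ingredients are borrowed. The degree bound in Lemma \ref{leaf} is the differentiation argument of Nadel \cite{Nad} and of Ein, K\"uchle and Lazarsfeld \cite{EKL}, as applied to curves of given degree by Hwang \cite{Hwa}. Our computation of $a$ follows Beltrametti, Sommese and Wi\'sniewski \cite{BSW}. The passage from bounded degree to complete intersections is the one used in \cite{BHB17}. Proposition \ref{uniform} adapts the repulsion principle of Rydin Myerson \cite{RM}, with translations of prime order in place of small real translations. The new steps are Lemma \ref{lift}, which carries a fibration from sections of bounded dimension up to $X$, and the summation in \S\ref{sec_sum}.

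The results fall short of (\ref{BMconj}) in three ways. For non-trivial fibrations with unequal degrees $d_i$ we cannot remove the term $1/k$. The value of $n_0(k)$ is effective but very large. Finally $L$ must be very ample, so that the cyclic covers above are included only when $w=1$.

\section{The determinant method}

We identify a variety with its set of complex points. Let $Y$ be irreducible and defined over a countable field $K\subset\C$. A point of $Y$ is \emph{generic} over $K$ if it lies in no proper closed subset defined over $\overline K$. Any two such points are conjugate under $\mathrm{Aut}(\C/\overline K)$. The \emph{locus} of a point over $\overline K$ is the smallest closed set defined over $\overline K$ which contains it. When no field is named we mean $K=\Q$. Implied constants may depend on $X$ and $k$ unless we say otherwise.

For $1\le j\le n$ let $G_j$ be the Grassmannian of linear subspaces of $\PP^N$ of codimension $n-j$, and let
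\[P_j=\{(\Lambda,x)\in G_j\times X: x\in\Lambda\}.\]
This variety is irreducible. For generic $\Lambda$ the section $X\cap\Lambda$ is smooth and irreducible of dimension $j$. By a \emph{$D$-curve} we mean an irreducible projective curve of degree at most $D$. We say that $X$ satisfies $C(m,D)$ if, for generic $(\Lambda,x)\in P_m$, there is a $D$-curve in $X\cap\Lambda$ through $x$.

\begin{prop}\label{detprop}
Let $3\le m<n$ and $D=m^{2m}$. If $X$ does not satisfy $C(m,D)$, then $a\le n-m+1$, and $N(U,B)\ll B^{n-m+2}$ for some dense open set $U$.
\end{prop}

We use the following form of the determinant method of Bombieri--Pila and Heath-Brown \cite{HB02}.

\begin{lemma}\label{det}
Let $Z\subset\A^{N+1}$ be irreducible over $\overline\Q$, of dimension $j\ge1$ and degree $d$. Then the integer points of $Z$ in $[-B,B]^{N+1}$ lie on $O_{N,d,\ep}(B^{jd^{-1/j}+\ep})$ irreducible proper subvarieties of $Z$, each of degree $O_{N,d,\ep}(1)$.
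\end{lemma}

If $Z$ is defined over $\Q$, this follows from the affine theorem of Marmon \cite{Mar10a} and B\'ezout's theorem. Otherwise it is enough to intersect $Z$ with a conjugate.

To prove the proposition, let $W\subset P_m$ be the set of $(\Lambda,x)$ such that $x$ lies on a $D$-curve in $X\cap\Lambda$. It is defined over $\Q$, and it is closed because Chow varieties are projective. By hypothesis $W\ne P_m$. Cutting by hyperplanes through $x$, we see that
\begin{equation}\label{bigdeg}
\deg Z>D\quad\text{if}\quad(\Lambda,x)\notin W,\quad x\in Z\subset X\cap\Lambda,\quad \dim Z\ge1,
\end{equation}
for irreducible closed $Z$.

We first bound $a$. Take smooth linear sections $X=Y_n\supset\dots\supset Y_m=X\cap\Lambda$ and a point $x\in Y_m$ with $(\Lambda,x)\notin W$. The theorem of Angehrn and Siu \cite[Theorem 10.4.2]{Laz} states that $K_{Y_m}+L$ has a section not vanishing at $x$, provided that
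\[\deg Z>\binom{m+1}{2}^{\dim Z}\]
for every positive-dimensional subvariety $Z\subset Y_m$ through $x$. This holds by (\ref{bigdeg}). For $t\ge1$, Kodaira vanishing shows that the restriction map
\[H^0(Y_{i+1},K_{Y_{i+1}}+(t+1)L)\to H^0(Y_i,K_{Y_i}+tL)\]
is onto. Hence $K_X+(n-m+1)L$ is effective, as required.

Next choose integral linear forms $\ell_0,\dots,\ell_{n-m}$, with common zero set $\Lambda_\infty$, such that $X\cap\Lambda_\infty$ has dimension $m-1$ and the open set
\[U=\{x\in X\setminus\Lambda_\infty:(\langle\Lambda_\infty,x\rangle,x)\notin W\}\]
is non-empty. Both are non-empty open conditions on the forms. Let $\x$ be a primitive vector representing a point counted by $N(U,B)$. Then $\bb=(\ell_i(\x))_i$ is non-zero, and takes $O(B^{n-m+1})$ values.

For fixed $\bb$, the equations $\ell_i(\x)=b_i$ cut out a variety $V_\bb$ in the affine cone over $X$. It maps isomorphically, preserving degrees, onto an open subset of $X\cap\langle\Lambda_\infty,x\rangle$. So its components have dimension at most $m$ and total degree at most $\deg X$. We apply Lemma \ref{det} repeatedly, at each stage discarding the varieties with no point above $U$. By (\ref{bigdeg}), those that remain are points or have degree greater than $D$. Since
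\[\sum_{j=1}^m jD^{-1/j}\le\frac{m(m+1)}{2m^2}<1,\]
we end with $O(B)$ points for each $\bb$. This proves Proposition \ref{detprop}.

\section{The fibration}

We now describe the varieties to which Proposition \ref{detprop} does not apply.

\begin{prop}\label{fib}
Given $m$ and $D$, there is a number $\delta=\delta(m,D)$ with the following property. Suppose that $X$ satisfies $C(m,D)$, and that $n$ is large in terms of $m$ and $D$. Then there are a dense open set $U\subset X$ and a smooth projective morphism $\pi:U\to S$ over $\Q$, with $\dim S\le\delta$, whose fibres are complete intersections in their spans, of a fixed multidegree $(d_1,\dots,d_R)$ with $d_i\ge2$ and $d_1\cdots d_R\le\delta$. Moreover (\ref{aformula}) holds. If $-K_X$ is a multiple of $L$, then $S$ is a point and $U=X$.
\end{prop}

Let $Y\subset\PP^N$ be an irreducible projective variety of dimension $j\ge1$, defined over a countable algebraically closed field $K$. We call two points of $Y$, both generic over $K$, \emph{linked} if they lie on a $D$-curve in $Y$. The \emph{leaf} of a generic point $x$ is the closure of the set of points that can be reached from $x$ by finitely many links. It contains every $D$-curve in $Y$ through $x$. We shall prove the following lemma in \S\ref{sec_leaf}.

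\begin{lemma}\label{leaf}
The leaf $F$ of $x$ is irreducible and defined over $K(x)$, and
\[\deg F\le(jD)^j.\]
Any point of $F$ which is generic over $K(x)$ can be reached from $x$ by at most $j$ links. The leaf does not change if $K$ is replaced by a larger such field over which $x$ is still generic.
\end{lemma}

Applied to $X$ itself this gives a degree bound depending on $n$, which is of no use to us. We therefore apply it to sections of bounded dimension, and show that their leaves fit together.

\begin{lemma}\label{lift}
Suppose that $X$ satisfies $C(m,D)$ and that $n>2m$. Then there are an integer $j\le2m$ and an irreducible closed set $\mathcal R\subset X\times X$, defined over $\Q$, such that the sets $F_x=\{y:(x,y)\in\mathcal R\}$ have the following properties.
\begin{enumerate}
\item[(i)] For generic $(\Lambda,x)\in P_j$, the leaf of $x$ in $X\cap\Lambda$ is $F_x\cap\Lambda$.
\item[(ii)] For generic $x$, the set $F_x$ is irreducible, of codimension less than $m$ in $X$, and of degree at most $(2mD)^{2m}$.
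\item[(iii)] For generic $(x,y)\in\mathcal R$, the point $y$ is generic in $X$ and $F_y=F_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For generic $(\Lambda,x)\in P_i$, write $F(\Lambda,x)$ for the leaf of $x$ in $X\cap\Lambda$, taken over $\overline{\Q(\Lambda)}$, and write $i-s(i)$ for its dimension. By hypothesis $s(m)\le m-1$.

Let $(\Lambda',\Lambda,x)$ be generic subject to $\Lambda'\in G_{i-1}$, $\Lambda\in G_i$, $\Lambda'\subset\Lambda$ and $x\in X\cap\Lambda'$. A point of $X\cap\Lambda'$ which is generic over $\Q(\Lambda',\Lambda)$ is also a generic point of $X\cap\Lambda$ over $\Q(\Lambda)$. Hence
\begin{equation}\label{nested}
F(\Lambda',x)\subset F(\Lambda,x)\cap\Lambda'.
\end{equation}
As $\Lambda'$ is a generic hyperplane of $\Lambda$ through $x$, it follows inductively that $s(i)\le s(i-1)$ for $i>m$. We can therefore choose $j$ with $m<j\le2m$ and $s(j-1)=s(j)=s$, say. Note that $j-s\ge2$.

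Let $I_i\subset G_i\times X\times X$ be the locus of $(\Lambda,x,y)$, where $(\Lambda,x)$ is generic in $P_i$ and $y$ is generic in $F(\Lambda,x)$ over $\Q(\Lambda,x)$. It is irreducible of dimension $\dim G_i+2i-s(i)$. Since leaves are canonically defined, $I_i$ is defined over $\Q$, and its fibre above a generic $(\Lambda,x)$ is $F(\Lambda,x)$.

Now consider the variety of all $(\Lambda',\Lambda,x,y)$ in which $\Lambda'\in G_{j-1}$, $\Lambda\in G_j$, $\Lambda'\subset\Lambda$, and $x,y$ are distinct points of $X\cap\Lambda'$. It has closed subsets
\[J'=\{(\Lambda',x,y)\in I_{j-1}\},\qquad J=\{(\Lambda,x,y)\in I_j\}.\]
These are bundles of projective spaces over open subsets of $I_{j-1}$ and $I_j$, so both are irreducible. If $g$ is the dimension of the variety of flags $\Lambda'\subset\Lambda$, then
\[\dim J'=g+2(j-1)-s,\qquad \dim J=g+(2j-s)-2.\]
By (\ref{nested}) we have $J'\subset J$, and hence $J'=J$.

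Fix any two distinct points $x,y\in X$. Any two members of $G_j$ through $x$ and $y$ can be joined by a sequence in which consecutive terms contain a common member of $G_{j-1}$ through $x$ and $y$. The equality $J'=J$ now shows that if $(\Lambda,x,y)\in I_j$ for one $\Lambda$, then this holds for every $\Lambda$ through $x$ and $y$. Taking $\mathcal R$ to be the image of $I_j$ in $X\times X$, we obtain (i).

For generic $x$ the set $F_x$ has pure dimension. By (i), its intersection with a generic $\Lambda$ through $x$ is irreducible of dimension $j-s\ge2$. By the theorems of Bertini and B\'ezout, $F_x$ is irreducible of dimension $n-s$ and has the same degree as this intersection. So (ii) follows from Lemma \ref{leaf}.

Finally let $(\Lambda,x,y)$ be generic in $I_j$. Then $(x,y)$ is generic in $\mathcal R$, and $\Lambda$ is generic among the spaces through $x$ and $y$. By Lemma \ref{leaf}, the pair $(\Lambda,y)$ is generic in $P_j$ and $F(\Lambda,y)=F(\Lambda,x)$. Thus $F_x\cap F_y\cap\Lambda$ has dimension $j-s$. If $F_x\ne F_y$, its dimension would be at most $\max(1,j-s-1)$. This proves (iii).
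\end{proof}

We can now prove Proposition \ref{fib}. The first step is to reduce to the case $D=1$. Let $(x,y)$ be generic in $\mathcal R$, and put $\delta_0=(2mD)^{2m}$. The variety $F_x$ has codimension $e<\delta_0$ in its span. Near its smooth point $y$ it is cut out in this span by $e$ forms of degree at most $\delta_0$, as one sees by projection. A line through $y$ lies in $F_x$ once it lies in these $e$ hypersurfaces, and this imposes at most $e\delta_0$ conditions. Hence the lines in $X$ through the generic point $y$ sweep out a cone of dimension greater than $n-m-\delta_0^2$. It follows that $X$ satisfies $C(m',1)$ with $m'=m+\delta_0^2$.

We apply Lemma \ref{lift} again with $(m',1)$ in place of $(m,D)$, and from now on $j$, $\mathcal R$ and $F_x$ refer to this second application. Put $\delta=(2m')^{2m'}$. Sending $x$ to the Chow point of $F_x$ gives a rational map $\pi$ from $X$ to a projective space, defined over $\Q$. By (iii), the closure of its fibre through a generic point $x$ is $F_x$. The map is given by sections of a line bundle $A$ whose common zero set $Z$ has codimension at least two.

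We claim that $F_x\cap Z=\emptyset$ for generic $x$. Let $(\Lambda,x')$ be generic in $P_j$, let $\ell\subset X\cap\Lambda$ be a line through $x'$, and let $\mathcal L$ be a component, containing $\ell$, of the variety of lines on $X$. The triples $(\ell',\Lambda'',x'')$ with $\ell'\in\mathcal L$ and $x''\in\ell'\subset\Lambda''$ form an irreducible variety which dominates $P_j$. By (i), the generic line $\ell'\in\mathcal L$ therefore lies in $F_{x''}$ for a generic point $x''\in\ell'$, and so is contracted by $\pi$. Since $\ell'$ passes through a generic point of $X$ it is free. Being generic in $\mathcal L$, it then avoids $Z$; see \cite[II.3.7 and II.3.11]{Kol}. Thus $A\cdot\ell=A\cdot\ell'=0$.

By Lemma \ref{leaf}, a generic pair in $\mathcal R$ is joined by a chain of at most $j$ lines on which $A$ is trivial. This is a closed condition, so it holds for every pair in $\mathcal R$. A section of $A$ which is non-zero at $x$ is non-zero along any such chain from $x$, and the claim follows.

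Consequently $\pi$ restricts to a projective morphism $U\to S$ above a dense open subset $S$ of its image. By generic smoothness we may take it to be smooth, with irreducible fibres of degree at most $\delta$. Bertram, Ein and Lazarsfeld \cite[Corollary 3]{BEL} show that a smooth variety of degree $d$ and codimension $e$ in $\PP^l$ is a complete intersection if $2de\le l$. We apply this to each fibre in its span, where $e<\delta$. For large $n$ the fibres are thus complete intersections, and after shrinking $S$ they have a fixed multidegree.

It remains to compute $a$. Let $\tau$ be the right-hand side of (\ref{aformula}). Then $\tau\ge n-2\delta$, so we may assume that $2\tau\ge n+3$. The restriction of $K_X$ to a fibre is $-\tau L$. Let $\mathcal F$ be the closure of the set of lines lying in fibres. Every $\ell\in\mathcal F$ satisfies
\begin{equation}\label{lines}
K_X\cdot\ell=-\tau,\qquad A\cdot\ell=0.
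\end{equation}
Counting equations shows that the members of $\mathcal F$ through a point of $U$ form a family of dimension at least $\tau-2$. By semicontinuity the same holds at every point of $X$. As these lines cover $X$, we have $a\ge\tau$.

Let $C$ be a rational curve with $\tau L\cdot C\le-K_X\cdot C\le n+1$. Then $C$ is a line, and its deformations through a point $x\in C$ form a family of dimension at least $-K_X\cdot C-2\ge\tau-2$. The directions of this family and those of $\mathcal F$ at $x$ are closed subsets of $\PP(T_xX)$. They must meet, since $2\tau-4\ge n-1$. Hence $C$ satisfies (\ref{lines}).

By Mori's cone theorem \cite[III.1.2]{Kol}, each $K_X$-negative extremal ray is spanned by a rational curve with $-K_X\cdot C\le n+1$. We have just seen that $K_X+\tau L$ is not negative on such a curve. So $K_X+\tau L$ is nef, and $a=\tau$. If $-K_X$ is a multiple of $L$, then it equals $\tau L$, and these curves generate the cone of curves. In that case $A$ is numerically trivial and $\pi$ is constant. This completes the proof of Proposition \ref{fib}.

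\section{Summing over the fibres}\label{sec_sum}

The coefficients of the equations of $X_t$ may be an arbitrarily large power of the height of $t$. We therefore need an estimate in which they play almost no part. By the singular locus of a form $G$ we mean the affine variety $\nabla G=\mathbf 0$.

\begin{prop}\label{uniform}
Let $f_1,\dots,f_R\in\Z[u_1,\dots,u_\nu]$ have degrees $d_i$ with $2\le d_i\le d$, and put $\Delta=d_1+\dots+d_R$. Let $Q\ge2$ be an integer and let $\sigma\ge2^{d+1}\Delta$. Suppose that for each prime $p\nmid Q$, every non-trivial $\F_p$-linear combination of leading forms of the $f_i$ having the same degree has a singular locus of codimension at least $\sigma$. Then for $P\ge1$ the number of common integer zeros of the $f_i$ in $[-P,P]^\nu$ is
\[\ll_{\nu,d,R}(\log Q)^\Delta P^{\nu-\Delta+\eta},\]
where $\eta=2^{d-1}\Delta^2/\sigma$. If the $d_i$ are all equal we may take $\eta=0$.
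\end{prop}

We prove this in \S\ref{sec_uniform}. It holds trivially when $R=0$. We now deduce the theorems.

Take $m=k+2$ and $D=m^{2m}$. If $C(m,D)$ fails, Proposition \ref{detprop} gives Theorem \ref{main} and shows that $a<n-k$. We may thus assume that we have the fibration $\pi:U\to S$ of Proposition \ref{fib}.

Put $s=\dim S$ and $\Delta=d_1+\dots+d_R$. Let $V_t\subset\C^{N+1}$ be the span of the cone over $X_t$, and let $M=n-s+R+1$ be its dimension. Then $a=M-\Delta$. The numbers $s$, $R$ and $\Delta$ are bounded in terms of $k$. For $t\in S(\Q)$ put $E_t=V_t\cap\Z^{N+1}$.

Distinct fibres are disjoint, while $2R$ forms in more than $2R$ variables have a non-trivial common zero. Therefore
\begin{equation}\label{disjoint}
\dim(V_t\cap V_{t'})\le2R\qquad(t\ne t').
\end{equation}
This forces the lattices $E_t$ to repel one another. We write $|\cdot|$ for the supremum norm.

\begin{lemma}\label{few}
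For each $T\ge1$ there is a set $\mathcal S(T)\subset S(\Q)$ with $O(T^{3s})$ elements and the following properties.
\begin{enumerate}
\item[(i)] It contains every $t$ for which $E_t$ has more than $3M/4+R$ linearly independent vectors of norm at most $T$.
\item[(ii)] The number of $x\in U(\Q)$ with $H(x)\le T$ and $\pi(x)\notin\mathcal S(T)$ is $O(T^{3M/4+R+4s})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T_1=\sqrt{N+1}\,T$, and choose a prime $p$ with $T_1^3<p\ll T^3$. The spaces $V_t$ lie on a fixed subvariety of a Grassmannian, of dimension at most $s$. So the reductions $E_t/pE_t\subset\F_p^{N+1}$ take $O(p^s)$ values. We divide $S(\Q)$ into classes accordingly.

For a given class, let $W$ be the span of all vectors of norm at most $T$ in the corresponding lattices, and choose a basis of $W$ from among these vectors. Put $w=\dim W$. The matrix formed by the basis has rank at most $M$ modulo $p$. If $w>M$, its $w\times w$ minors are therefore divisible by $p^{w-M}$. They have size at most $T_1^w$ and are not all zero, so $w\le3M/2$.

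By (\ref{disjoint}) there is at most one $t_0\in S(\C)$ with $\dim(V_{t_0}\cap W)>3M/4+R$. If there is one, and it is rational, we place it in $\mathcal S(T)$. This gives (i).

The points in (ii) which belong to this class lie in $(U\setminus X_{t_0})\cap\PP(W)$, where nothing is removed if $t_0$ does not exist. This is an open subset of $X\cap\PP(W)$ of dimension at most $s+3M/4+R-1$. Its closure has total degree at most $\deg X$, and so has $O(T^{s+3M/4+R})$ points of height at most $T$. Summing over the classes gives (ii).
\end{proof}

Set $\kappa=\Delta+3s+1$ and $\nu=M-\kappa$. For large $n$ we have
\[\nu>3M/4+R>2R,\qquad 3M/4+R+4s\le a-1.\]
Let $\lambda_t\ge1$ be the $\nu$-th successive minimum of $E_t$. Lemma \ref{few}(i) shows that
\begin{equation}\label{lambda}
\#\{t\in S(\Q):\lambda_t\le T\}\ll T^{3s}.
\end{equation}
A fibre with $\lambda_t>B$ has $O(B^{\nu-1})$ points of height at most $B$. By Lemma \ref{few}(ii), all such fibres together contribute
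\[\ll B^{3s+\nu-1}+B^{a-1}\ll B^{a-1}.\]
Thus
\begin{equation}\label{split}
N(U,B)=\sum_{\lambda_t\le B}N(X_t,B)+O(B^{a-1}).
\end{equation}

We next control the primes of bad reduction. After shrinking $S$ at the outset, we may suppose that $S$ is affine, and that a basis of $V_t$ and equations for $X_t$ in that basis are given by regular functions on $S$. There is an integer $Q_0\ge2$ such that, for $p\nmid Q_0$ and at every point of $S$ modulo $p$, the basis stays independent and the equations define a smooth complete intersection. Let $Q_t$ be $Q_0$ times the common denominator of the coordinates of $t$.

By (\ref{disjoint}), any $\nu$-dimensional subspace of $V_t$ determines $t$. Since the characteristic is zero, $t$ is obtained from this subspace by one of finitely many rational maps. The lattice $E_t$ provides such a subspace of height $O(\lambda_t^\nu)$, and so
\[\log Q_t\ll\log(2\lambda_t).\]

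Suppose that $\lambda_t\le B$. Take a reduced basis $\bb_1,\dots,\bb_M$ of $E_t$, ordered by length, as in \cite[Lemma 1]{HB02}. If $|\sum u_i\bb_i|\le B$, then $u_i\ll B$ for all $i$, and $u_i\ll B/\lambda_t$ for $i>\nu$. In these coordinates $X_t$ is given by integral forms $F_1,\dots,F_R$ which define a smooth complete intersection modulo each $p\nmid Q_t$.

Let $G$ be a non-trivial combination modulo such a prime of forms $F_i$ of the same degree. Its singular locus meets $F_1=\dots=F_R=0$ only at the origin, and so has dimension at most $R$. After we set the last $\kappa$ variables equal to zero, the singular locus has dimension at most $R+\kappa$, since only $\kappa$ of its equations are lost. We may therefore fix $u_{\nu+1},\dots,u_M$ and apply Proposition \ref{uniform} with $\sigma=\nu-R-\kappa$. This yields
\begin{equation}\label{fibre}
N(X_t,B)\ll B^{a+\eta}\lambda_t^{-\kappa}(\log 2\lambda_t)^\Delta.
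\end{equation}
Here $\eta\le1/k$ once $n$ is large in terms of $k$, and $\eta=0$ if the $d_i$ are equal.

Since $\kappa>3s$, the series $\sum_t\lambda_t^{-\kappa}(\log2\lambda_t)^\Delta$ converges by (\ref{lambda}). Theorem \ref{main} now follows from (\ref{split}) and (\ref{fibre}).

For large $n$ every fibre satisfies (\ref{BHB}), so that $N(X_t,B)=(c(X_t)+o(1))B^a$ for each fixed $t\in S(\Q)$. This gives the lower bound in Theorem \ref{asymp}, and also (\ref{manin}) when $S$ is a point. When $\eta=0$ we obtain (\ref{manin}) from (\ref{split}) and (\ref{fibre}) by dominated convergence.

Theorem \ref{cor}(i) follows, since $a$ is an integer whenever $a>n-k$. Theorem \ref{cor}(ii) follows from the last assertion of Proposition \ref{fib}, which shows that $X$ itself satisfies (\ref{BHB}).

\section{Proof of Proposition \ref{uniform}}\label{sec_uniform}

In this section implied constants depend only on $\nu$, $d$ and $R$. We write $e(z)=e^{2\pi iz}$, and $\|\cdot\|$ for the distance to the nearest integer vector. A \emph{weight} is a smooth function supported in $[-2,2]^\nu$ whose derivatives of order at most $\nu+1$ are $O(1)$. We need Birch's form of Weyl's inequality without the usual factor $P^\ep$.

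\begin{lemma}\label{weyl}
Let $w$ be a weight and let $p>d\ge2$ be prime. Let $g$ be a real polynomial of degree $d$ with leading form $G/p$, where $G$ is integral and its singular locus modulo $p$ has codimension at least $\sigma$. If $1\le Z\le\min(P,p)$ and $pZ^{d-1}\le P^d$, then
\[\sum_{\uu\in\Z^\nu}w(\uu/P)e(g(\uu))\ll P^\nu Z^{-\sigma/2^{d-1}}.\]
\end{lemma}

\begin{proof}
Call the sum $P^\nu\Sigma$. For $\h=(\h_1,\dots,\h_{d-1})$ let $\Gamma(\h)\in\Z^\nu$ be the symmetric multilinear map with $\Gamma(\uu,\dots,\uu)=(d-1)!\,\nabla G(\uu)$. We difference $d-1$ times, and apply Poisson summation to the remaining linear sum. This gives
\[|\Sigma|^{2^{d-1}}\ll P^{-(d-1)\nu}\sum_{|\h|\le4P}\bigl(1+P\|\Gamma(\h)/p\|\bigr)^{-\nu-1}.\]
Let $\mathcal N(Y,\theta)$ be the number of $\h$ with $|\h|<Y$ and $\|\Gamma(\h)/p\|<\theta$. Fix all but one of the $\h_i$. Divide the range of the remaining one into $O(1)$ cubes of side less than $P$, and divide $(\R/\Z)^\nu$ into cubes of side about $1/(2P)$. Subtracting vectors which belong to the same pair of cubes, for each $i$ in turn, we see that the sum above is $O(\mathcal N(P,P^{-1}))$.

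Applying Davenport's shrinking lemma \cite[Lemma 12.6]{Dav} to each $\h_i$, as in \cite[\S2]{Bir}, we have
\[\mathcal N(P,P^{-1})\ll(P/Z)^{(d-1)\nu}\mathcal N(Z,Z^{d-1}P^{-d}).\]
Since $Z^{d-1}P^{-d}\le1/p$, every $\h$ counted on the right has $\Gamma(\h)\equiv\mathbf 0\pmod p$. This condition defines a cone which meets the diagonal in the singular locus of $G$, so it has codimension at least $\sigma$. As $Z\le p$, the cone contains $O(Z^{(d-1)\nu-\sigma})$ vectors with $|\h|<Z$, by \cite[Lemma 4]{BHB09}. The lemma follows.
\end{proof}

We turn to the proposition. If $P\le C\log Q$, for a large constant $C$, the trivial bound suffices. Otherwise Chebyshev's estimate shows that for every $y\ge P$ there is a prime $p\nmid Q$ in $(y/2,y]$, and such a prime exceeds both $d$ and $P^{1/2}$. Fix a non-negative weight $w$ with $w\ge1$ on $[-1,1]^\nu$, and put
\[S(\bal)=\sum_{\uu\in\Z^\nu}w(\uu/P)e(\bal\cdot\ff(\uu)).\]

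For the first assertion take $Z=P^{2^{d-1}\Delta/\sigma}\le P^{1/2}$. For each degree $j$ that occurs, choose a prime $p_j\nmid Q$ with
\[\tfrac12P^jZ^{1-j}<p_j\le P^jZ^{1-j}.\]
We count solutions of the congruences $f_i\equiv0\pmod{p_{d_i}}$. Their number is at most
\[\prod_{i}p_{d_i}^{-1}\sum_{a_i\bmod p_{d_i}}\bigl|S(a_1/p_{d_1},\dots,a_R/p_{d_R})\bigr|.\]
If some $a_i$ is non-zero, we apply Lemma \ref{weyl} in the largest degree for which this happens, and find that $S\ll P^\nu Z^{-\sigma/2^{d-1}}=P^{\nu-\Delta}$. The remaining term contributes $O(P^{\nu-\Delta}Z^\Delta)$, which is $O(P^{\nu-\Delta+\eta})$.

Now suppose that every $d_i$ equals $d$, as we may in the second assertion. For $1\le Z\le P^{1/2}$ choose a prime $p\nmid Q$ with $\frac12P^dZ^{1-d}<p\le P^dZ^{1-d}$. If $\mathbf a\in\Z^R$ is non-zero modulo $p$, then $S(\bal+\mathbf a/p)\overline{S(\bal)}$ equals
\[\sum_{|\mathbf v|\le4P}\ \sum_{\uu}w\Bigl(\frac{\uu}{P}\Bigr)w\Bigl(\frac{\uu+\mathbf v}{P}\Bigr)
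e\Bigl(\frac{\mathbf a\cdot\ff(\uu)}{p}+\bal\cdot\bigl(\ff(\uu)-\ff(\uu+\mathbf v)\bigr)\Bigr).\]
The vector $\bal$ does not enter the leading form of the phase. By Lemma \ref{weyl} the product is therefore $O(P^{2\nu}Z^{-\sigma/2^{d-1}})$.

Hence, for a suitable constant $C_1$, the set
\[\mathfrak E(Z)=\{\bal\in(\R/\Z)^R:|S(\bal)|>C_1P^\nu Z^{-\sigma/2^d}\}\]
has $p^R$ pairwise disjoint translates. Its measure is at most $p^{-R}\ll P^{-\Delta}Z^\Delta$. Let $Z$ run over the powers of two up to $P^{1/2}$. Since $\sigma/2^d\ge2\Delta$, the number of common zeros is at most
\[\int_{(\R/\Z)^R}|S(\bal)|\,d\bal\ll\sum_ZP^\nu Z^{-2\Delta}\,P^{-\Delta}Z^\Delta+P^{\nu-\Delta}\ll P^{\nu-\Delta}.\]
This completes the proof of Proposition \ref{uniform}.

\section{Proof of Lemma \ref{leaf}}\label{sec_leaf}

We construct points $x_i$ with loci $Z_i$ over $\overline{K(x)}$, starting from $x_0=x$. If some $D$-curve $C\subset Y$ through $x_i$ is not contained in $Z_i$, we take $x_{i+1}$ to be generic on $C$ over $K(x,x_i,C)$. Then $Z_{i+1}$ contains $C$, and so strictly contains $Z_i$. The process stops after $l\le j$ steps. Put $z=x_l$ and $F=Z_l$. Each $Z_i$ contains $x$, so each $x_i$ is generic in $Y$ over $K$.

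Let $K_F\subset\overline{K(x)}$ be the algebraic closure of the field generated over $K$ by the Chow point of $F$. Any point of $F$ which is generic over $K_F$ is conjugate to $z$. So every $D$-curve in $Y$ through such a point lies in $F$.

Choose $\gamma\in\mathrm{Aut}(\C/K)$ with $\gamma x=z$. We show by induction that $\gamma Z_i\subset F$, which is clear for $i=0$. Take a conjugate $(y,y')$ of $(\gamma x_i,\gamma x_{i+1})$ over $\overline{K(z)}$ which is algebraically independent of $x$ over that field. Then $y$ and $y'$ are generic on $\gamma Z_i$ and $\gamma Z_{i+1}$ over $K(x,z)$. Since $z\in\gamma Z_i\subset F$, the point $y$ is generic on $F$ over $K(x)$. The $D$-curve joining $y$ to $y'$ therefore lies in $F$, and so $\gamma Z_{i+1}\subset F$.

It follows that $\gamma F=F$ and $\gamma K_F=K_F$. Hence $x=\gamma^{-1}z$ is generic on $F$ over $K_F$. Writing $f=\dim F$, we deduce that $K_F$ has transcendence degree $j-f$ over $K$. Any point of $F$ which is generic in $Y$ over $K$ must then be generic in $F$ over $K_F$, so no sequence of links from $x$ can leave $F$. On the other hand the conjugates of $z$ over $\overline{K(x)}$ are dense in $F$, and each is reached by $l$ links. Thus $F$ is the leaf of $x$. Being canonical, it is defined over $K(x)$.

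Suppose that $x$ remains generic over a larger field $K'$. We may choose $x_1,\dots,x_l$ to be independent of $K'$ over $\overline{K(x)}$. The same construction is then valid over $K'$, and produces the same leaf.

It remains to bound the degree. Let $V$ be the space of complex forms of degree $t$ modulo the ideal of $F$. For $y$ generic on $F$ over $K_F$, let $V_\mu(y)$ consist of the elements vanishing to order at least $\mu$ at $y$. Each $K_F$-derivation $\partial$ of $\C$ acts on $V$ through the coefficients.

Choose a transcendence basis $v_1,\dots,v_f$ of $K_F(F)$. We dehomogenize $g\in V$, and write $g^{(\beta)}$ for its partial derivatives with respect to the $v_i$. If $g\in V_\mu(y)$, and the multi-index $\beta$ has order less than $\mu$, we may apply $\partial$ to the equation $g^{(\beta)}(y)=0$ to get
\[(\partial g)^{(\beta)}(y)=-\sum_{i=1}^f g^{(\beta+\mathbf e_i)}(y)\,\partial(v_i(y)).\]
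The numbers $v_i(y)$ are algebraically independent over $K_F$, so their images under $\partial$ may be prescribed freely. For $\mu\ge1$ and $g\in V_\mu(y)$ we conclude that $\partial g\in V_{\mu-1}(y)$ for all $\partial$, and that $g\in V_{\mu+1}(y)$ if $\partial g\in V_\mu(y)$ for all $\partial$.

We claim that
\begin{equation}\label{shift}
V_{\mu+tD}(x_i)\subset V_\mu(x_{i+1})\qquad(\mu\ge1).
\end{equation}
For $\mu=1$ this is B\'ezout's theorem on the curve joining $x_i$ to $x_{i+1}$. If it holds for $\mu$, and $g\in V_{\mu+1+tD}(x_i)$, then $g$ and every $\partial g$ lie in $V_{\mu+tD}(x_i)\subset V_\mu(x_{i+1})$. Hence $g\in V_{\mu+1}(x_{i+1})$, which proves (\ref{shift}).

Applying (\ref{shift}) along the chain, we obtain $V_{ltD+1}(x)\subset V_1(z)$. The first space is defined over $\overline{K(x)}$, over which $z$ is generic in $F$, and so it is zero. Therefore
\[\dim V\le\binom{ltD+f}{f}.\]
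Letting $t\to\infty$ gives $\deg F\le(jD)^f\le(jD)^j$. This completes the proof of Lemma \ref{leaf}.

\end{document}
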